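\documentclass[11pt,a4paper]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\X}[2]{|#1|_{X^{#2}}}
\newcommand{\Y}[2]{|#1|_{Y^{#2}}}
\newcommand{\tn}[1]{[\![#1]\!]}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}

\begin{frontmatter}

\title{Einstein equations with conformal boundary conditions: well-posedness and geometric uniqueness in the optimal Gevrey space}
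\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the vacuum Einstein equations with a timelike boundary on which the conformal class of the induced metric and the mean curvature are prescribed. An and Anderson conjectured that this problem is well-posed, but its linearization is now known to be ill-posed for smooth data. We prove that the nonlinear problem is locally well-posed, with geometric uniqueness, in every Gevrey class of index $1<s\le 3$. No smallness, symmetry or convexity is assumed. The index $3$ is optimal, in the sense that the linearized problem is ill-posed for every $s>3$. The proof rests on energy estimates with a shrinking Gevrey radius and on a cancellation given by the Bianchi identity.
\end{abstract}

\begin{keyword}
Einstein equations, initial boundary value problem, conformal boundary conditions, Gevrey class, geometric uniqueness.

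\MSC[2020] 35Q76, 35L53, 83C05.
\end{keyword}

\end{frontmatter}

\section{Introduction and the main result}

The Cauchy problem for the Einstein equations has been understood since the work of Choquet-Bruhat \cite{CB}. Much less is known in the presence of a timelike boundary. The difficulty is that natural geometric boundary conditions lead to a loss of derivatives in the energy estimates. In this paper we treat the conformal boundary conditions of Anderson \cite{And}, and we determine the Gevrey classes in which the loss can be overcome.

Let $\Sigma$ be a compact real-analytic manifold with boundary, of dimension $n\ge3$, and put
\[
M_T=[0,T]\times\Sigma,\qquad S=\{0\}\times\Sigma,\qquad \cC=[0,T]\times\p\Sigma .
\]
Given $\Lambda\in\mathbb R$, we look for a Lorentzian metric $g$ on $M_T$, with $S$ spacelike and $\cC$ timelike, such that
\begin{equation}\label{ibvp}
\left\{
\begin{aligned}
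&E(g):=\Ric(g)-\Lambda g=0 &&\text{in } M_T,\\
&g|_{TS}=g_S,\quad k(g)=k &&\text{on } S,\\
&[\,g|_{T\cC}]=[\gamma_*],\quad H(g)=H_* &&\text{on } \cC,\\
&g(n_S,\nu)=\Theta &&\text{on } \p S .
\end{aligned}\right.
\end{equation}
Here $n_S$ and $k(g)$ are the future unit normal and the second fundamental form of $S$. Likewise $\nu$ and $H(g)=\dv_g\nu$ are the inward unit normal and the mean curvature of $\cC$, and $[\gamma_*]$ is a conformal class. The initial data satisfy the constraint equations
\begin{equation}\label{constr}
\mathrm{Scal}(g_S)-|k|^2+(\tr k)^2=(n-1)\Lambda,\qquad \dv_{g_S} k=d\tr k .
\end{equation}
The corner angle $\Theta$ has to be prescribed, since otherwise uniqueness fails, cf. \cite{LSW,AA3}.

We first recall what is known about this problem and related ones.

\subsection{Other boundary conditions}
The first well-posed initial boundary value problem for the vacuum equations is due to Friedrich-Nagy \cite{FN}, and one in harmonic gauge was found by Kreiss-Reula-Sarbach-Winicour \cite{KRSW}. Their boundary data depend on the gauge. This raises the question of geometric uniqueness \cite{Fr}, that is, of recognizing from geometric data when two solutions are isometric. Fournodavlos-Smulevici \cite{FS1,FS2} solved this question for totally geodesic and for umbilic boundaries. An-Anderson \cite{AA1} proved well-posedness for a prescribed boundary metric under a convexity assumption. Without such an assumption the linearization of that problem can be ill-posed \cite{AA0}. They also treated twisted Dirichlet data \cite{AA2}, which are not fully geometric.

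\subsection{Conformal boundary conditions}
In Riemannian signature, Anderson \cite{And} showed that the conformal class and the mean curvature are elliptic boundary data. An-Anderson \cite[Conjecture 2.3]{AA0} conjectured that the same data give a well-posed problem in Lorentzian signature, and these conditions are now widely used in the physics of gravity in a finite region.

Anninos-Galante-Maneerat \cite{AGM} and Liu-Santos-Wiseman \cite{LSW} then found, in a flat spherical cavity, linear modes of angular momentum $\ell$ which grow like $e^{c\ell^{1/3}t}$. Liu-Reall-Santos-Wiseman \cite{LRSW} deduced that the linearized problem is ill-posed in $C^\infty$ and in Sobolev spaces. The best positive result is that of An-Anderson \cite{AA3}: at a vacuum metric whose derivatives of all orders are uniformly bounded, the linearized map from solutions to data is injective and has dense range. To our knowledge, no general existence theorem for the nonlinear problem \eqref{ibvp} was available in any function space. See \cite{ADG} for a recent account of the question.

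\subsection{Statement of the main results}

\noindent{\bf Notation.} Let $s>1$. A function belongs to the Gevrey class $G^s$ if, in a finite analytic atlas,
\[
|\p^\alpha f|\le C R^{|\alpha|}(|\alpha|!)^s\quad\text{for all }\alpha .
\]
We say that $f_j\to0$ in $G^s$ if this holds with a fixed $R$ and with constants $C_j\to0$. The class $G^s$ is stable under composition, inversion of maps and solving ordinary differential equations \cite{Kom}. Its elements extend across $S$ and $\cC$, with control of the constants \cite{Bru}. A tensor is \emph{flat} on a set if all its derivatives vanish there.

\begin{definition}\label{defcomp}
A Lorentzian metric on $M_T$ is \emph{admissible} if it is of class $G^s$, $S$ is spacelike and $\cC$ is timelike. The data $(g_S,k,[\gamma_*],H_*,\Theta)$ are \emph{compatible in $G^s$} if \eqref{constr} holds and they are induced by some admissible metric $\bar g$ such that $E(\bar g)$ is flat on the corner $\p S$. An admissible metric $\bar g$ is an \emph{approximate solution} if $E(\bar g)$ is flat on all of $S$.
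\end{definition}

\begin{remark}
This is the usual corner compatibility condition of infinite order, and it is necessary for the existence of a $G^s$ solution. It is preserved by any $G^s$ change of $([\gamma_*],H_*)$ which is flat at $t=0$. Thus the boundary data are free for $t>0$.
\end{remark}

\begin{theorem}[Existence and stability]\label{thex}
Let $1<s\le3$. For all data compatible in $G^s$, the problem \eqref{ibvp} has an admissible solution on $M_T$ for some $T>0$.

Moreover, suppose that approximate solutions $\bar g_j$ converge in $G^s$ to a solution $g$. Then, for some $T'>0$ and all large $j$, the data induced by $\bar g_j$ have a solution $g_j$ on $M_{T'}$, and $g_j\to g$ in $G^s$.
\end{theorem}

\begin{theorem}[Geometric uniqueness]\label{thun}
Let $1<s\le3$, and let $g,g'$ be admissible solutions of \eqref{ibvp} with the same data. Then $\varphi^*g'=g$ for a $G^s$ diffeomorphism $\varphi$ between two neighborhoods of $S$ in $M_T$, which is the identity on $S$ and on $\cC$.
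\end{theorem}

\begin{theorem}[Optimality of the index]\label{thopt}
Let $s>3$ and $\Lambda=0$. Consider the flat spacetime $\mathbb R\times\mathbb D\times\mathbb T^{n-2}$, where $\mathbb D$ is the unit disc, and let $\gamma$ be its boundary metric. There are complex solutions $h_\ell$ of the linearized problem
\[
\Ric'(h_\ell)=0,\qquad h_\ell|_{T\cC}=\varphi_\ell\,\gamma,\qquad H'(h_\ell)=0,
\]
such that, as $\ell\to\infty$, we have $|\varphi_\ell|\to\infty$ at every boundary point with $t>0$, while
\[
\forall\ R>0,\qquad \sup_{\alpha\in\mathbb Z_+^{n+1}}\frac{\|\p^\alpha h_\ell|_{t=0}\|_{L^2}}{R^{|\alpha|}(|\alpha|!)^s}\longrightarrow0 .
\]
\end{theorem}

\begin{remark}
Gauge transformations which fix $\cC$ do not change $\varphi_\ell$, so no choice of gauge removes this instability. Theorem \ref{thopt} is a Gevrey version of the result of \cite{LRSW} and uses modes of the kind found there. It concerns the linearized problem only, and we do not claim nonexistence for the nonlinear problem when $s>3$. The main new results are Theorems \ref{thex} and \ref{thun}.
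\end{remark}

\begin{remark}
Our starting point is the method of Li-Yang \cite{LY} for the hyperbolic hydrostatic Navier-Stokes equations. They weight the $m$-th derivatives by $\rho(t)^{m+1}/(m!)^2$, times a power of $m+1$, with $\rho$ decreasing. Each integration in time then gains a factor $m+1$. Hence an operator of second order in time can pay for a lost derivative, even though it contains no derivatives in some directions.

With $(m!)^s$ in place of $(m!)^2$, a derivative costs $(m+1)^s$ and inverting a wave operator gains $(m+1)^{s+1}$. We apply this to the wave operator \emph{tangent to the boundary}, which on solutions is minus the square of the normal derivative. We deduce that solving a Neumann problem gains $(m+1)^{(s+1)/2}$. Together with the cancellation \eqref{levi} below, this closes the estimates when $s\le3$.

The use of an auxiliary unknown to exhibit a cancellation is inspired by the Gevrey theory of the Prandtl equation \cite{DGV,LMY}. The localization by scaling and the splitting of the linearized metric are standard, and both are used in \cite{AA3}. For $s=3$ our Neumann gain is two thirds of a derivative, an exponent familiar from the trace estimates of Tataru \cite{Tat}.
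\end{remark}

\section{Well-posedness of the linearized system}\label{seclin}

In Sections \ref{seclin}--\ref{secun} we assume $1<s\le3$ and put $s_*=(s+1)/2$. The restriction $s\le3$ is used through
\begin{equation}\label{s3}
0<s-s_*=s_*-1\le1 .
\end{equation}
Given a gauge metric $\bar g$, define
\[
V^i(g)=g^{jl}\big(\Gamma^i_{jl}(g)-\Gamma^i_{jl}(\bar g)\big),\qquad \cR(g)=-2E(g)+\Lie_{V(g)}g,\qquad \cF=(\cR,V,H).
\]
Then $\cR(g)=0$ is a quasilinear wave system. For two triples we write $f\doteq f'$ if their first components agree in the region considered and the other two agree on its timelike boundary.

In this section we work near the Minkowski metric $\eta$. The coordinates are $(t,x,y)=(x^0,\dots,x^n)$, the boundary is $\{y=0\}$, and the indices $a,b$ run from $0$ to $n-1$. We write $\p$ for the full gradient. Fix $c_0\in\,]1/2,1[$ and put
\[
\tau=t-y/2,\qquad Q=\{y\ge0,\ \tau\le1\},\qquad K=Q\cap\{t\ge-1+c_0|(x,y)|\}.
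\]
The set $K$ is compact and $|\tau|\le1$ on $K$. Let $\cD$ be the space of smooth functions or tensors on $Q$ supported in $K$. A \emph{past set} is a set $Q\cap\{t<\Phi(x,y)\}$ where $\Phi$ is $c_0$-Lipschitz. For instance $Q\setminus K$ is a past set.

Let $Z_a=\p_a$ and $Z_n=\delta\p_y$, where $\delta\in\,]0,1]$ is fixed in Subsection \ref{subsc}. For $1\le\theta\le2$ define
\[
\rho=\theta e^{-\tau},\qquad L_{\rho,m}=\frac{\rho^{m+1}}{(m!)^s},\qquad
\X{v}{r}=\sum_{m=0}^\infty(m+1)^r\max_{|\alpha|=m}\|L_{\rho,m}Z^\alpha v\|_{L^2(Q)} .
\]
For the coefficients we use the norms
\[
[f]_\theta=\sum_{m=0}^\infty\frac{(m+1)^{30}}{(m!)^s}\max_{|\alpha|=m}\|\rho^mZ^\alpha f\|_{L^\infty(K)},\qquad
\tn{f}_\theta=\sum_{|\alpha|\le6}[\p^\alpha f]_\theta .
\]
Constants denoted by $C_0$ depend only on $n,s,c_0$, and those denoted by $C$ may also depend on $\delta$. The following inequalities, for $v\in\cD$ and $|r|\le20$, are proved in the Appendix:
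\begin{gather}
\X{fv}{r}\le[f]_\theta\X{v}{r},\qquad [ff']_\theta\le[f]_\theta[f']_\theta,\qquad \X{v}{r}\le C_0[v]_\theta,\label{prod}\\
\X{Z_iv}{r}\le C_0\X{v}{r+s},\qquad \X{v}{r+s}\le C_0\X{\p v}{r},\label{der}\\
\sum_{m=0}^\infty(m+1)^r\max_{|\alpha|=m}\|L_{\rho,m}[Z^\alpha,f]v\|_{L^2}\le[f]_\theta\X{v}{r+1-s},\label{com}\\
\tn{v}_{\theta'}\le C(\theta-\theta')^{-N}\X{v}{0}\qquad(1\le\theta'<\theta),\label{cau}
\end{gather}
where $N$ depends only on $n$. All the norms increase with $\theta$. If one of them is finite for $\theta$, then all of them are finite for every $\theta'<\theta$.

We assume throughout this section that
\begin{equation}\label{small}
g-\eta,\ \bar g-\eta\in\cD,\qquad \tn{g-\eta}_\theta+\tn{\bar g-\eta}_\theta+|\Lambda|\le\eps .
\end{equation}
We denote by $\nu$, $\gamma$ and $H(g)$ the unit normal, the induced metric and the mean curvature of all the level sets of $y$. A symmetric tensor $h$ is \emph{conformal on the boundary} if $h_{ab}$ is a multiple of $\gamma_{ab}$ at $y=0$.

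\begin{theorem}[Linear estimate]\label{thlin}
There are $\delta,\eps_0>0$, depending only on $n,s,c_0$, with the following properties. Let $1<\theta\le2$ and let \eqref{small} hold with $\eps\le\eps_0$.
\begin{enumerate}[(i)]
\item For every triple $f\in\cD$ with $[f]_\theta<\infty$ there is $h\in\cD$, conformal on the boundary, such that $\cF'(g)h\doteq f$ and
\[
\tn{h}_{\theta'}\le C(\theta-\theta')^{-N}[f]_\theta\qquad(1\le\theta'<\theta).
\]
\item Let $h\in\cD$ be conformal on the boundary, with $[h]_\theta<\infty$. If $\cF'(g)h\doteq0$ in a past set $\Omega$, then $h=0$ in $\Omega$.
\end{enumerate}
\end{theorem}

We write $O_k$ for any differential operator of order at most $k$ whose coefficients $f$ satisfy $[\p^\alpha f]_\theta\le C\eps$ for $|\alpha|\le2$. By \eqref{prod} and \eqref{small}, this holds when $f$ is an analytic function, vanishing at the origin, of $\Lambda$ and of the derivatives of $g-\eta$ and $\bar g-\eta$ up to order four. All remainders below are of this kind. Put
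\[
W=\gamma^{ab}\p_a\p_b,\qquad P=\nu^2+W,\qquad \dv\beta=\gamma^{ab}\p_a\beta_b ,
\]
where the vector field $\nu$ acts on tensors componentwise. Then $\nu=\p_y+O_1$, $P=\Box_\eta+O_2$ and $\Box_g=P+O_1$. We also need the auxiliary norm
\[
\Y{v}{r}=\X{v}{r}+\X{Pv}{r-s-1}.
\]
For $k=0,1$, the commutator of $P$ with an operator $O_k$ has order $k+1$ and small coefficients. Hence \eqref{prod} and \eqref{der} give, for $|r|\le5$,
\begin{equation}\label{Yder}
\Y{\p v}{r-s}\le C\Y{v}{r},\qquad \Y{O_kv}{r-ks}\le C\eps\Y{v}{r}\quad(k=0,1).
\end{equation}

We use the following classical facts on scalar mixed problems, cf. \cite{Ik1,Ik2}. Let $\eps$ be small and $F,G\in\cD$. Then the equation $Pv=F$, with either $v=0$ or $\nu v=G$ on $y=0$, has a unique smooth solution vanishing for $\tau\le-1$. The speed of propagation is less than $1/c_0$. So $v$ vanishes in any past set in which $F$ and $G|_{y=0}$ vanish, and in particular $v\in\cD$.

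\begin{proposition}\label{prsc}
Let $|r|\le2$, $1<\theta\le2$, and let $v\in\cD$ solve $Pv=F$. For suitable $\delta$ and small $\eps$ the following holds. If $v=0$ on $y=0$, then
\begin{equation}\label{dir}
\Y{v}{r}\le C\X{F}{r-s-1}.
\end{equation}
If $\nu v=G$ on $y=0$, with $G\in\cD$, then
\begin{align}
\Y{v}{r}&\le C\big(\X{F}{r-s-1}+\Y{G}{r-s_*}\big),\label{neu}\\
\X{\nu v}{r-s_*}&\le C\big(\X{F}{r-s}+\Y{G}{r-s_*}\big).\label{neu2}
\end{align}
\end{proposition}

We prove this proposition in Subsection \ref{subsc}, after deducing Theorem \ref{thlin} from it.

\subsection{Proof of Theorem \ref{thlin}: existence}

Let $c=(n-2)/n>0$. We split a symmetric tensor $h$ as
\[
\zeta=h(\nu,\nu),\quad \beta_a=h(\nu,\p_a),\quad \phi=\gamma^{ab}h_{ab},\quad
\sigma_{ab}=h_{ab}-\frac{\phi}{n}\gamma_{ab},\quad \psi=\frac{\zeta+c\phi}{2}.
\]
The unknown is $U=(\sigma,\zeta,\psi,\beta)$. We omit from it the component $\sigma_{00}$, which is determined by $\gamma^{ab}\sigma_{ab}=0$. The map $h\mapsto U$ is a constant isomorphism plus $O_0$.

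The following facts are checked in the Appendix. The components of $\cR'(g)h$ in this splitting are $PU-\mathcal AU$, with $\mathcal A=O_1$. The one-form $\mathsf v$ dual to $V'(g)h$ and the variation of the mean curvature are given by
\begin{equation}\label{bops}
\begin{aligned}
\mathsf v(\nu)&=\tfrac12\nu(\zeta-\phi)+\dv\beta+O_0U,\\
\mathsf v_a&=\nu\beta_a-\p_a\psi+\gamma^{bb'}\p_b\sigma_{b'a}+O_0U,\\
H'(g)h&=\tfrac12\nu\phi-\dv\beta+O_0U .
\end{aligned}
\end{equation}
We form the combinations $\mathsf v(\nu)+H'h$ and $\mathsf v(\nu)+(1+c)H'h$, and note that the tangential derivatives of $\sigma$ vanish on the boundary when $\sigma$ does. The linear problem is then equivalent to
\begin{equation}\label{sys}
\left\{
\begin{aligned}
&PU=F &&\text{in } Q,\\
&\sigma=0,\quad \nu\zeta=G^\zeta,\quad \nu\psi-c\dv\beta=G^\psi,\quad \nu\beta_a-\p_a\psi=G^\beta_a &&\text{on } y=0 .
\end{aligned}\right.
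\end{equation}
Here
\[
F=\mathcal AU+f_1,\qquad G=\mathcal BU+f_2,\qquad \mathcal B=O_0 .
\]
The source $f_1$ is a pointwise linear function of the first component of $f$, and $f_2$ is one of the other two. Thus $[f_1]_\theta+[f_2]_\theta\le C[f]_\theta$.

The last two boundary conditions in \eqref{sys} are coupled at top order. To separate them we introduce
\[
q_U=\nu\psi+\dv\beta .
\]
By the definition of $P$,
\begin{equation}\label{qbc}
\nu q_U=P\psi+\gamma^{ab}\p_a(\nu\beta_b-\p_b\psi)+[\nu,\dv]\beta,\qquad [\nu,\dv]=O_1 .
\end{equation}
The cancellation we need is the following identity, valid for every smooth $U$:
\begin{equation}\label{levi}
Pq_U=\mathcal Mq_U+\mathcal NU+\mathcal K(PU-\mathcal AU),\qquad
\mathcal NU=O_1(\nu\beta)+O_1\beta+O_2(\sigma,\zeta,\psi).
\end{equation}
Here $\mathcal M=O_1$, and $\mathcal K$ is a first order operator with constant coefficients plus $O_1$. The point is that $\mathcal N$ contains no second derivatives of $\beta$ other than first derivatives of $\nu\beta$. This identity is also proved in the Appendix.

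We now treat $q$ as an independent unknown. Given $(U,q)$, form $F$ and $G$ as above, together with
\[
F^q=\mathcal Mq+\mathcal NU+\mathcal Kf_1,\qquad G^q=F^\psi+\dv G^\beta+[\nu,\dv]\beta .
\]
Define $(U',q')$ by $Pq'=F^q$ and $PU'=F$, with the boundary conditions
\begin{equation}\label{tri}
\nu q'=G^q,\quad \sigma'=0,\quad \nu\zeta'=G^\zeta,\quad \nu\psi'=\frac{G^\psi+cq'}{1+c},\quad \nu\beta'_a=\p_a\psi'+G_a^\beta .
\end{equation}
These are scalar problems, solved in the order in which they are written. We claim that $(U,q)\mapsto(U',q')$ is a contraction of the Banach space of pairs in $\cD$ with finite norm
\[
\mathcal E(U,q)=\Y{\beta}{0}+\X{\nu\beta}{-s_*}+\Y{(\sigma,\zeta,\psi)}{s_*-1}+\Y{q}{-1}.
\]

Put $B=\eps\,\mathcal E(U,q)+[f]_\theta$. Since $\Y{U}{0}\le C\mathcal E(U,q)$, \eqref{Yder} gives
\[
\Y{F}{-s}+\Y{G}{0}+\Y{G^q}{-s}\le CB .
\]
Next, $s_*-1-2s=-s-s_*$, so that \eqref{der} and the form of $\mathcal N$ give
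\[
\X{\mathcal NU}{-s-s_*}+\X{\mathcal Mq}{-s-1}\le CB .
\]
As $s_*\le2$, it follows that $\X{F^q}{-s-2}\le CB$. We apply Proposition \ref{prsc} with $r=-1$, then with $r=s_*-1$, then with $r=0$. Using \eqref{s3} in each line, we obtain
\begin{align*}
\Y{q'}{-1}&\le C\big(\X{F^q}{-s-2}+\Y{G^q}{-1-s_*}\big)\le CB,\\
\Y{(\sigma',\zeta',\psi')}{s_*-1}&\le C\big(\X{F}{s_*-s-2}+\Y{G}{-1}+\Y{q'}{-1}\big)\le CB,\\
\Y{\beta'}{0}+\X{\nu\beta'}{-s_*}&\le C\big(\X{F}{-s}+\Y{G}{-s_*}+\Y{\psi'}{s-s_*}\big)\le CB .
\end{align*}
Thus
\[
\mathcal E(U',q')\le C\eps\,\mathcal E(U,q)+C[f]_\theta .
\]
The map is affine, so for small $\eps$ it is a contraction. Its fixed point satisfies $\mathcal E(U,q)\le C[f]_\theta$.

At the fixed point, \eqref{qbc} and \eqref{levi} show that $w=q_U-q$ solves $Pw=\mathcal Mw$, with $\nu w=0$ on $y=0$. The energy estimate \eqref{en} below gives $w=0$. The condition on $\psi$ in \eqref{tri} now reads $\nu\psi-c\dv\beta=G^\psi$, so $U$ solves \eqref{sys}. Finally $\X{h}{0}\le C[f]_\theta$, and \eqref{cau} proves (i).

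\subsection{Proof of Theorem \ref{thlin}: the domain of dependence}

Put $f=\cF'(g)h$. After decreasing $\theta$ slightly, all norms of $h$ and $f$ are finite. By \eqref{qbc} and \eqref{levi}, the pair $(U,q_U)$ is a fixed point of the contraction above. It is therefore the limit of the iterates starting from zero.

The source $f_1$ vanishes in $\Omega$, and $f_2$ vanishes on $\Omega\cap\{y=0\}$. The latter enters \eqref{tri} only through its boundary values and their tangential derivatives. Hence every iterate vanishes in $\Omega$, and so does $h$. This proves (ii).

\subsection{Proof of Proposition \ref{prsc}}\label{subsc}

For $\lambda\ge1$ let $\|v\|_\lambda=\|e^{-\lambda\tau}v\|_{L^2(Q)}$, and let $\|v\|_{\lambda,\mathrm{top}}$ be the corresponding norm on $Q\cap\{\tau=1\}$. The shrinking of the radius enters through the identity
\[
\|L_{\rho,m}v\|_{L^2}=\theta^{m+1}(m!)^{-s}\|v\|_{m+1}.
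\]

\noindent{\it Step 1. A first estimate.} We treat both boundary conditions, with $G=0$ in the Dirichlet case. Multiply $Pv=F$ by $e^{-2\lambda\tau}\p_tv$ and integrate. The level sets of $\tau$ are spacelike, so
\[
\lambda\|\p v\|_\lambda^2+\|\p v\|_{\lambda,\mathrm{top}}^2\le C\|F\|_\lambda\|\p v\|_\lambda+C\Big|\int_{y=0}\widetilde G\,\p_tv\Big|,\qquad \widetilde G=e^{-2\lambda\tau}\,dy(\nu)\,G .
\]
Integrating over $Q$ the identity
\[
\p_y(\widetilde G\p_tv)-\p_t(\widetilde G\p_yv)=\p_y\widetilde G\,\p_tv-\p_t\widetilde G\,\p_yv,
\]
we bound the boundary term by
\[
C\big(\|\p G\|_\lambda+\lambda\|G\|_\lambda\big)\|\p v\|_\lambda+C\|G\|_{\lambda,\mathrm{top}}\|\p v\|_{\lambda,\mathrm{top}} .
\]
An integration in $t$ gives $\lambda^2\|G\|_\lambda^2+\lambda\|G\|^2_{\lambda,\mathrm{top}}\le C\|\p_tG\|_\lambda^2$. Hence
\begin{equation}\label{en}
\lambda\|\p v\|_\lambda\le C\big(\|F\|_\lambda+\|\p G\|_\lambda\big).
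\end{equation}

Let $|r|\le5$, and let $E_M$ be the sum defining $\X{\p v}{r-s}$, truncated at $m\le M$. We estimate separately the contributions of the multi-indices with $\alpha_n=0$ and with $\alpha_n\ge1$.

If $\alpha_n=0$, then $Z^\alpha v$ solves a problem of the same type. Its source is $Z^\alpha F-[Z^\alpha,P]v$, and in the Neumann case its boundary datum is $Z^\alpha G-[Z^\alpha,\nu]v$. We apply \eqref{en} with $\lambda=|\alpha|+1$. Both $[Z^\alpha,P]$ and $\p[Z^\alpha,\nu]$ are of the form $[Z^\alpha,O_2]$. So the truncated forms of \eqref{com} and \eqref{der} bound this contribution by
\[
C\big(\X{F}{r-s-1}+\X{G}{r-1}\big)+C\eps E_M .
\]

If $\alpha_n\ge1$, write $Z^\alpha=\delta Z^{\alpha'}\p_y$. This contribution is at most $C_0\delta$ times the norm $\X{\p_y\p v}{r-2s}$, truncated at $M-1$. By the equation, $\p_y\p v$ is a combination of $F$, $\p v$ and $\p_a\p v$, with coefficients of norm $[\,\cdot\,]_\theta\le2$. So the contribution is at most $C_0\delta(E_M+\X{F}{r-s-1})$.

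We fix $\delta$ with $C_0\delta\le1/4$, take $\eps$ small and let $M\to\infty$. In view of \eqref{der},
\begin{equation}\label{crude}
\X{v}{r}\le C\big(\X{F}{r-s-1}+\X{G}{r-1}\big),\qquad |r|\le5 .
\end{equation}
This proves \eqref{dir}. It remains to improve the gain on $G$ from $1$ to $s_*$.

\smallskip
\noindent{\it Step 2. Recovering $v$ from $\nu v$.} We claim that, for all $v\in\cD$ and $\kappa\ge\lambda\ge1$, without any boundary condition,
\begin{equation}\label{key0}
\lambda\|\p v\|_\lambda\le C\Big(\|Pv\|_\lambda+\kappa\|\nu v\|_\lambda+\frac\lambda\kappa\|\p(\nu v)\|_\lambda\Big)+\frac{C\eps}{\kappa}\big(\|\p^2v\|_\lambda+\|\p v\|_\lambda\big).
\end{equation}
Along the flow $\Phi_\xi$ of $\nu$, the function $y$ increases and $\tau$ decreases, since $\nu\tau$ is close to $-1/2$. Thus $Q$ is invariant for $\xi\ge0$, and we can define
\[
Jv=\int_0^\infty\kappa e^{-\kappa\xi}\,v\circ\Phi_\xi\,d\xi .
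\]
The function $z=Jv$ is smooth, has compact support in $Q$, and solves $z-\kappa^{-1}\nu z=v$.

The field $\nu$ points inward on $\p Q$, and the Euclidean divergence of $e^{-2\lambda\tau}\nu$ is positive. Hence $\int_Qe^{-2\lambda\tau}z\,\nu z\le0$ for every compactly supported $z$. It follows that $J$ is the inverse of $1-\kappa^{-1}\nu$ on such functions, and that
\[
\|Jv\|_\lambda\le\|v\|_\lambda,\qquad J\nu=\nu J=\kappa(J-1).
\]
For any differential operator $A$ we also have
\begin{equation}\label{Jcom}
AJv=JAv+\kappa^{-1}J[A,\nu]Jv .
\end{equation}
Taking $A=\p$ and $A=\p^2$, and absorbing the commutators, we find
\[
\|\p Jv\|_\lambda\le C\|\p v\|_\lambda,\qquad \|\p^2Jv\|_\lambda\le C\big(\|\p^2v\|_\lambda+\|\p v\|_\lambda\big).
\]
Taking $A=W=P-\nu^2$ in \eqref{Jcom} then gives
\[
\|WJv\|_\lambda\le\|Pv\|_\lambda+2\kappa\|\nu v\|_\lambda+C\eps\kappa^{-1}\big(\|\p^2v\|_\lambda+\|\p v\|_\lambda\big).
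\]
On each level set of $y$, $W$ is a wave operator and there is no lateral boundary. Its energy estimate, integrated in $y$, reads $\lambda\|\p_aJv\|_\lambda\le C\|WJv\|_\lambda$. Moreover $v-Jv=-\kappa^{-1}J\nu v$, so that
\[
\|\p(v-Jv)\|_\lambda\le C\kappa^{-1}\|\p(\nu v)\|_\lambda .
\]
This proves \eqref{key0} for the derivatives $\p_av$. The derivative $\p_yv$ is a combination of these and of $\nu v$, and $\lambda\le\kappa$. So \eqref{key0} holds.

We apply \eqref{key0} to $Z^\alpha v$, with
\[
|\alpha|=m,\qquad \lambda=m+1,\qquad \kappa=(m+1)^{s_*} .
\]
We multiply by $(m+1)^{r-s-1}\theta^{m+1}(m!)^{-s}$, take the maximum over $\alpha$ and sum over $m$. By \eqref{com} and \eqref{der}, the commutator of $Z^\alpha$ with $P$ contributes at most $C\eps\X{v}{r}$. Its commutators with $\nu$ and $\p\circ\nu$ contribute at most $C\eps\X{v}{r+1-s_*}$. Since $s+1=2s_*$, we get
\[
\X{\p v}{r-s}\le C\big(\X{Pv}{r-s-1}+\X{\nu v}{r-s_*}+\X{\p(\nu v)}{r-s_*-s}\big)+C\eps\big(\X{v}{r}+\X{v}{r+s-s_*-1}\big).
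\]
By \eqref{s3} and \eqref{der}, the last two terms can be absorbed when $\X{v}{r}$ is finite. In that case
\begin{equation}\label{key}
\X{v}{r}\le C\big(\X{Pv}{r-s-1}+\X{\nu v}{r-s_*}\big).
\end{equation}

\smallskip
\noindent{\it Step 3. The Neumann problem.} Write $v=v_1+v_2$, where $v_1$ has data $(F,0)$ and $v_2$ has data $(0,G)$. For $v_1$, both \eqref{neu} and \eqref{neu2} follow from \eqref{crude}, because $\X{\nu v_1}{r-s_*}\le C\X{v_1}{r+1}$ by \eqref{s3}.

For $v_2$ we may assume $\Y{G}{r-s_*}<\infty$. By \eqref{crude}, all norms of $v_2$ are finite for $\theta'<\theta$. We argue with such a $\theta'$ and let $\theta'\uparrow\theta$ at the end. The function $w=\nu v_2-G$ vanishes on $y=0$ and satisfies
\[
Pw=[P,\nu]v_2-PG .
\]
Hence \eqref{crude} and \eqref{s3} yield
\[
\X{\nu v_2}{r-s_*}\le C\Y{G}{r-s_*}+C\eps\X{v_2}{r+s-s_*-1}\le C\Y{G}{r-s_*}+C\eps\X{v_2}{r}.
\]
On the other hand, \eqref{key} gives $\X{v_2}{r}\le C\X{\nu v_2}{r-s_*}$. For small $\eps$, both quantities are therefore bounded by $C\Y{G}{r-s_*}$. This proves Proposition \ref{prsc}, and with it Theorem \ref{thlin}.

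\section{Well-posedness of the nonlinear system}\label{secnl}

In this section we prove Theorem \ref{thex}. We first solve the gauged system near $\eta$ by Newton's method with a loss of radius, in the manner of Moser \cite{Mos}.

\begin{proposition}\label{prnl}
There is $\eps_1>0$ with the following properties. Let $g_0,\bar g,\Lambda$ satisfy \eqref{small} with $\theta=2$ and $\eps=\eps_1$.
\begin{enumerate}[(i)]
\item If $f\in\cD$ and $[f]_2\le\eps_1$, there is $u\in\cD$, conformal on the boundary for $g_0$, such that
\[
\cF(g_0+u)\doteq\cF(g_0)+f,\qquad \tn{u}_1\le C[f]_2 .
\]
It vanishes in every past set in which $f$ vanishes.
\item Let $d\in\cD$ be conformal on the boundary for $g_0$, with $\tn{d}_2\le\eps_1$. If $\cF(g_0+d)\doteq\cF(g_0)$ in a past set $\Omega$, then $d=0$ in $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\mathcal Q(g,h)=\cF(g+h)-\cF(g)-\cF'(g)h$. The map $\cF$ is an analytic function of the $2$-jets of $g$ and $\bar g$, and $[\,\cdot\,]_\theta$ is an algebra norm. Hence, under \eqref{small} and for $\tn h_\theta$ small,
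\[
[\mathcal Q(g,h)]_\theta\le C\tn{h}_\theta^2 .
\]
Let $\theta_j=1+2^{-j}$ and $f_0=f$. Given $g_j$ and $f_j$, solve $\cF'(g_j)h_j\doteq f_j$ by Theorem \ref{thlin} with $\theta=\theta_j$, and put
\[
g_{j+1}=g_j+h_j,\qquad f_{j+1}=-\mathcal Q(g_j,h_j).
\]
Then $\cF(g_j)+f_j\doteq\cF(g_0)+f$, and all the $g_j$ induce the same conformal class on $y=0$.

Let $e_j=[f_j]_{\theta_j}$. As long as the smallness conditions hold, there is a fixed $A\ge2$ such that
\begin{equation}\label{newton}
\tn{h_j}_{\theta_{j+1}}\le A^{j+1}e_j,\qquad e_{j+1}\le A^{j+1}e_j^2 .
\end{equation}
If $e_0\le A^{-3}$, induction gives $e_j\le A^{-2j}e_0$ and $\sum_{i\le j}\tn{h_i}_{\theta_{i+1}}\le2Ae_0$. So the smallness conditions persist when $\eps_1$ is small, and $u=\sum h_j$ solves the problem. If $f$ vanishes in a past set, then so do all the $h_j$ and $f_j$, by Theorem \ref{thlin}(ii). This proves (i).

For (ii), let $d_0=d$ and solve $\cF'(g_0)d_{j+1}\doteq-\mathcal Q(g_0,d_j)$ by Theorem \ref{thlin}. By assumption, $\cF'(g_0)d\doteq-\mathcal Q(g_0,d)$ in $\Omega$. So Theorem \ref{thlin}(ii) and induction give $d_j=d$ in $\Omega$ for all $j$. On the other hand, \eqref{newton} holds with $h_j=d_{j+1}$ and $e_j=[\mathcal Q(g_0,d_j)]_{\theta_j}$. Hence $d_j\to0$.
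\end{proof}

\subsection{Localization}\label{subloc}

Let $g$ be a $G^s$ Lorentzian metric near a point $p$ of a manifold with timelike boundary. After an affine change of coordinates, $g(p)=\eta$, and either $p=0$ and the manifold is $\{y\ge0\}$, or $p=(0,0,1/4)$ is an interior point. For small $\varsigma>0$ put, componentwise,
\[
f^\varsigma(z)=f\big(p+\varsigma(z-p)\big).
\]
Replacing all metrics $g$ by $g^\varsigma$, and $\Lambda$ by $\varsigma^2\Lambda$, multiplies the rescaled components of $\cF$ by powers of $\varsigma$. So it preserves our equations.

Fix cutoffs $\chi_1,\chi_2\in G^{s'}$, with $1<s'<s$, supported in $\{|z-p|<1/5\}$. We take $\chi_1=1$ near $p$ and $\chi_2=1$ near the support of $\chi_1$. Their restrictions to $Q$ belong to $\cD$. Each derivative of $f^\varsigma$ carries a factor $\varsigma$, so
\begin{equation}\label{scal}
f\in G^s,\quad f(p)=0\quad\Longrightarrow\quad \tn{\chi_if^\varsigma}_2\to0\quad\text{as }\varsigma\to0 .
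\end{equation}
We call $\eta+\chi_2(g^\varsigma-\eta)$ the \emph{localization} of $g$.

\begin{lemma}\label{germ}
Let $g,g'$ and the gauge metric $\bar g$ be of class $G^s$ near $p$, with $\bar g(p)=g(p)$. Suppose that $g=g'$ on the past side of a spacelike hypersurface through $p$. Suppose also that, near $p$, we have $\cF(g)\doteq\cF(g')$ and $g,g'$ induce the same conformal class on the boundary. Then $g=g'$ near $p$.
\end{lemma}

\begin{proof}
Let $D$ be the Euclidean distance from $p$ in the variables $(x,y)$. Near $p$, the tensor $g'-g$ is supported in $\{t\ge-c_1D\}$ for some $c_1<1$. Fix $c_0\in\,]\max(c_1,1/2),1[$. Localize $\bar g$, let $g_0$ be the localization of $g$, and let $d=\chi_1(g'-g)^\varsigma$. By \eqref{scal}, these satisfy the smallness conditions of Proposition \ref{prnl} for small $\varsigma$.

Consider the past set $\Omega=\{t<t_0-c_0D\}$, which is a neighborhood of $p$ when $t_0>0$. For small $t_0$ it meets the support of $d$ only inside a ball on which $\chi_1=1$. Hence $\cF(g_0+d)\doteq\cF(g_0)$ in $\Omega$, and Proposition \ref{prnl}(ii) applies.
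\end{proof}

\subsection{Proof of Theorem \ref{thex}}

{\it Step 1. An approximate solution.} Let $\bar g_0$ be a metric as in Definition \ref{defcomp}, extended across $S$ and $\cC$, and take it as gauge metric. We use the following result of Leray-Ohya \cite{LO}. A quasilinear wave system with $G^s$ coefficients, and with $G^s$ Cauchy data on a spacelike hypersurface, has a local $G^s$ solution. It yields $\bar g_0+u$ near $S$ such that
\[
\cR(\bar g_0+u)=0,\qquad u=\p_tu=0\ \text{ on } t=0 .
\]
The equation determines the higher $t$-derivatives of $u$ at $t=0$ recursively. Since $\cR(\bar g_0)=-2E(\bar g_0)$ is flat on $\p S$, so is $u$.

By the Bianchi identity, every solution of $\cR(g)=0$ satisfies
\begin{equation}\label{Veq}
\Box_gV+\Ric(g)V=0 .
\end{equation}
For $g=\bar g_0+u$ we have $V=0$ on $S$. The constraints \eqref{constr} then give $\nabla V=0$ on $S$, as in \cite{CB}. By \eqref{Veq}, $V$ is flat on $S$, and hence so is $E(\bar g_0+u)$.

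Let $y$ be a collar coordinate for $\p\Sigma$, and let $\chi(y)$ be a $G^s$ cutoff equal to $1$ near $0$. Put
\[
\bar g=\bar g_0+u-\chi(y)\big(u|_{y=0}+y\,\p_yu|_{y=0}\big).
\]
The last term is flat on $S$, and $\bar g-\bar g_0=O(y^2)$. Thus $\bar g$ is an approximate solution which induces the given data. From now on it is the gauge metric.

\smallskip
\noindent{\it Step 2. Local solutions.} Let $p\in S$. In the coordinates of Subsection \ref{subloc}, $S$ is a spacelike hyperplane. We choose $c_0$ so that its past side is a past set. Let $e$ be equal to $2E(\bar g)$ on the future side of $S$, and to zero on the past side. Then $e\in G^s$, by flatness.

We apply Proposition \ref{prnl}(i), taking the localization of $\bar g$ both as $g_0$ and as gauge metric, with
\[
f=(\varsigma^2\chi_1e^\varsigma,\,0,\,0).
\]
Note that $V(\bar g)=0$. Undoing the scaling, we obtain near $p$ in $M_T$ a $G^s$ solution of
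\begin{equation}\label{red}
\left\{
\begin{aligned}
&\cR(g)=0,\qquad g-\bar g\ \text{ is flat on } S,\\
&V(g)=0,\quad H(g)=H_*,\quad [\,g|_{T\cC}]=[\gamma_*]\quad\text{on }\cC .
\end{aligned}\right.
\end{equation}

\smallskip
\noindent{\it Step 3. Gluing.} Extend each local solution by $\bar g$ to the past of $S$. By Lemma \ref{germ}, two of them agree near every point of $S$ in their common domain. Cover $S$ by finitely many open sets whose closures lie in such domains. By compactness, the local solutions agree on the overlaps for $t\le T$, if $T$ is small. They define a solution $g$ of \eqref{red} on $M_T$.

The field $V(g)$ solves the linear wave system \eqref{Veq}, with zero Cauchy data and zero Dirichlet data. So it vanishes near $S$, and $E(g)=0$ there. After decreasing $T$, the metric $g$ solves \eqref{ibvp}.

\smallskip
\noindent{\it Step 4. Stability.} Let $\bar g_j\to g$ be as in the theorem, extended to the past so that the convergence persists. We carry out Steps 2 and 3 with the gauge metrics $\bar g_j$, in coordinates normalized for $g$. At each point of $S$, one value of $\varsigma$ works for all large $j$, because the constant $R$ in the convergence is fixed.

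Since $E(\bar g_j)\to E(g)=0$ in $G^s$ on $M_T$, the sources $f$ tend to zero. By Proposition \ref{prnl}(i), the local solutions converge to $g$ in $G^s$. For the same reason as before, the neighborhoods given by Lemma \ref{germ} can then be taken independent of large $j$. So the gluing takes place on a common $M_{T'}$. This completes the proof of Theorem \ref{thex}.

\section{Geometric uniqueness}\label{secun}

We now prove Theorem \ref{thun}. An isometry which fixes $S$ pointwise and preserves its future side is determined near $S$, because its differential on $S$ is determined. So it suffices to construct $\varphi$ near each $p\in S$, and the local maps then glue as in Step 3 above. We treat $p\in\p S$. At interior points the same proof applies without Step 2.

\smallskip
\noindent{\it Step 1. Matching the Taylor series on $S$.} Extend $g$ and $g'$ as $G^s$ metrics across $S$ and $\cC$. In Gaussian normal coordinates from $\{t=0\}$, the Einstein equations determine all derivatives of the metric on $S$ from $(g_S,k)$. Composing the two normal exponential maps, we obtain a $G^s$ diffeomorphism $\Psi$ which fixes $S$ and is such that $\Psi^*g-g'$ is flat on $S$.

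\smallskip
\noindent{\it Step 2. Matching the boundaries.} Let $\iota$ be the inclusion of $\cC$, and let $\iota'=\Psi\circ\iota$. With respect to $g$, these two embeddings induce the same conformal class and the same mean curvature, up to errors which are flat on $\p S$. We claim that $\iota'-\iota$ is flat on $\p S$.

Let $e_S$ be the inward unit normal of $\p S$ in $S$. On $\p S$ we have
\[
\nu=-\Theta\,n_S+\sqrt{1+\Theta^2}\,e_S ,
\]
and likewise for $g'$. The map $d\Psi$ fixes $e_S$ and sends $n_S'$ to $n_S$. So it sends $\nu'$ to $\nu$ and preserves $T\cC$. On $T\cC$ it is conformal, fixes $T\p S$ and preserves the future side. It is therefore the identity, and $\iota'-\iota=O(t^2)$.

Suppose that $\iota'-\iota=t^jY+O(t^{j+1})$ with $j\ge2$, where $Y$ is a vector field along $\p S$. Let $Y^\flat$ be the restriction of $g(Y,\cdot)$ to $T\cC$. The induced metrics differ by
\[
j\,t^{j-1}\big(dt\otimes Y^\flat+Y^\flat\otimes dt\big)+O(t^j).
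\]
The form in parentheses must be a multiple of $\gamma$, and its rank is at most $2<n$. Hence $Y^\flat=0$. The mean curvatures differ by
\[
-j(j-1)\,t^{j-2}\gamma^{00}g(Y,\nu)+O(t^{j-1}).
\]
Here $\gamma^{00}\ne0$, because $\p S$ is spacelike. So $Y=0$, and the claim follows by induction.

In a chart at $p$, replace $\Psi(t,x,y)$ by $\Psi(t,x,y)-(\iota'-\iota)(t,x)$. This changes $\Psi$ by a term which is flat on $S$, and the new map fixes both $S$ and $\cC$. Replacing $g'$ by $\Psi_*g'$, we may assume that $g'-g$ is flat on $S$. We then choose the extensions so that $g'=g$ in the past of $S$.

\smallskip
\noindent{\it Step 3. Wave coordinates.} Replace $g$ and $g'$ by their localizations at $p$, with $c_0$ as in Step 2 of the previous section. Solve
\[
\Box_g(x^i+w^i)=0\ \text{ in } Q,\qquad w^i=0\ \text{ on } y=0,\qquad w^i\in\cD,
\]
and define $w'$ in the same way from $g'$. Since $\Box_g=P+O_1$, \eqref{dir} and a Neumann series give these solutions. By \eqref{cau}, $\tn w_1+\tn{w'}_1\le C\eps$.

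Thus $\Phi=\mathrm{id}+w$ and $\Phi'=\mathrm{id}+w'$ are $G^s$ diffeomorphisms near $p$ which fix $\{y=0\}$ pointwise. They coincide in the past of $S$. Take as gauge metric the constant metric equal to $\Phi_*g$ at $\Phi(p)$. Then $V=0$ for both $\Phi_*g$ and $\Phi'_*g'$. These two metrics agree in the past of $\Phi(S)$, are Einstein in its future near $\Phi(p)$, and have the same boundary data. By Lemma \ref{germ} they agree near $\Phi(p)$.

So $\varphi=\Phi'^{-1}\circ\Phi$ is an isometry from $g$ to $g'$ which fixes $S$ and $\cC$. Theorem \ref{thun} is proved.

\section{Optimality of the Gevrey index}

Finally we prove Theorem \ref{thopt}. For $n=3$, unstable modes in a cylinder and the limit equation \eqref{airy} below appear in \cite{LRSW}, where a complex root is found numerically. We give a complete argument because Gevrey bounds are needed.

Write the flat metric as $g=g_3+|dz|^2$, with $g_3=-dt^2+dr^2+r^2d\vartheta^2$. Let $J_\ell$ be the Bessel function and put
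\[
u=e^{-i\omega t+i\ell\vartheta}J_\ell(\omega r),\qquad \mu=\omega^2-\ell^2,\qquad b=\frac{n-1}{n-2}.
\]
Let $\chi(r)\in G^2$ vanish for $r\le1/2$ and equal $1$ near $r=1$. Define
\[
h=u\Big(-2g_3+\frac{2}{n-2}|dz|^2\Big)+\Lie_Yg,\qquad
Y=b\,\chi(r)\,u|_{r=1}\Big(\frac i\omega\p_t-\frac{i\ell}{\omega^2}\p_\vartheta+\frac{\mu}{\omega^2}\p_r\Big).
\]
The first part of $h$ solves the wave equation and is annihilated by $\dv_g-\frac12d\tr_g$. Hence $\Ric'(h)=0$. On $T\cC$ we have $\Lie_Yg=2bu(-dt^2+d\vartheta^2)$, so that
\[
h|_{T\cC}=\frac{2u}{n-2}\,\gamma .
\]
For the outward normal, the two parts of $h$ change the mean curvature by $u-\p_ru$ and by $-(\Box_\gamma+1)Y^r$ respectively. Thus $H'(h)=0$ if and only if
\begin{equation}\label{disp}
\omega J_\ell'(\omega)-J_\ell(\omega)+b\,\frac{\mu(\mu+1)}{\omega^2}J_\ell(\omega)=0 .
\end{equation}

Put $\omega=\ell-(\ell/2)^{1/3}w$. By \cite[\S\S10.19, 10.20]{DLMF}, locally uniformly in $w\in\mathbb C$,
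\[
(\ell/2)^{1/3}J_\ell(\omega)\to\Ai(w),\qquad (\ell/2)^{2/3}J'_\ell(\omega)\to-\Ai'(w).
\]
After division by $-2(\ell/2)^{1/3}$, equation \eqref{disp} therefore converges to
\begin{equation}\label{airy}
\Ai'(w)-2bw^2\Ai(w)=0 .
\end{equation}

Let $\mathsf m=\Ai'/\Ai$. We recall from \cite[\S\S9.2, 9.9]{DLMF} that the zeros $-a_j$ of $\Ai$ are real with $a_j>2$, that $\mathsf m(0)=-0.729\ldots$, and that $\mathsf m<0$ on $[-1,\infty[$. For $|w|\le1$, the Hadamard product of $\Ai$ gives
\[
|\mathsf m(w)-\mathsf m(0)|=\Big|\sum_j\frac{w}{a_j(a_j+w)}\Big|\le\mathsf m(-1)-\mathsf m(0)<|\mathsf m(0)| .
\]
So $|\mathsf m|<2<2b$ on the closed unit disc. By Rouch\'e's theorem, \eqref{airy} has two roots in this disc. They are not real, since $\mathsf m<0$ on $[-1,1]$, so they are complex conjugate. By Hurwitz's theorem, \eqref{disp} has for large $\ell$ a root $\omega=\ell+O(\ell^{1/3})$ with
\begin{equation}\label{grow}
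\operatorname{Im}\omega\ge C^{-1}\ell^{1/3},\qquad |J_\ell(\omega)|\ge C^{-1}\ell^{-1/3}.
\end{equation}

It remains to estimate $h$ at $t=0$. We have $|J_j(\omega)|\le C6^{|j-\ell|}$ for all $j\in\mathbb Z$. For $0\le j\le2\ell$ this follows from the bounds on $J_\ell(\omega)$ and $J'_\ell(\omega)$ and the three-term recurrence. For other $j$ it follows from $|J_j(\omega)|\le e^{|\operatorname{Im}\omega|}$. Let $u_j=e^{ij\vartheta}J_j(\omega r)$. Green's formula gives
\[
|\operatorname{Im}\omega^2|\,\|u_j\|^2_{L^2(\mathbb D)}\le2\pi|\omega J_j'(\omega)J_j(\omega)|,
\]
and hence $\|u_j\|_{L^2}\le C6^{|j-\ell|}$. A Cartesian derivative of $u_j$ is $\omega$ times a fixed combination of $u_{j\pm1}$. So $\|\p^\alpha u|_{t=0}\|_{L^2}\le C(C\ell)^m$ for $|\alpha|=m$.

On $r\ge1/2$, Cauchy's inequalities give $|\p^\alpha e^{i\ell\vartheta}|\le C^{m+1}(\ell+m)^m$. We also have $\xi^m\le(m!)^se^{s\xi^{1/s}}$ for $\xi\ge0$. Hence, for every $R>0$,
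\[
\|\p^\alpha h|_{t=0}\|_{L^2}\le C_R\,e^{C_R\ell^{1/s}}R^m(m!)^s .
\]
Fix $\varkappa$ with $1/s<\varkappa<1/3$. By \eqref{grow}, the tensors $h_\ell=e^{-\ell^\varkappa}h$ have the required properties. Theorem \ref{thopt} is proved.

\appendix

\section{Some computation}

\begin{proof}[\bf Proof of \eqref{prod}--\eqref{cau}]
In the Leibniz formula for $Z^\alpha(fv)$ with $|\alpha|=m$, the coefficients of the terms with $k$ derivatives on $f$ add up to $\binom mk$. We have
\[
\binom mkL_{\rho,m}=\binom mk^{1-s}\frac{\rho^k}{(k!)^s}L_{\rho,m-k},\qquad (m+1)^r\le(k+1)^{|r|}(m-k+1)^r .
\]
Summing the convolution gives the first two inequalities in \eqref{prod}. The third holds because $K$ is compact.

In the commutator only the terms with $k\ge1$ occur, and then $\binom mk\ge(m+1)/(k+1)$. So
\[
(m+1)^r\binom mk^{1-s}\le(k+1)^{s-1}(m+1)^{r+1-s}\le(k+1)^{30}(m-k+1)^{r+1-s},
\]
which gives \eqref{com}.

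The inequalities \eqref{der} follow from $L_{\rho,m}=\rho^{-1}(m+1)^sL_{\rho,m+1}$ and from $e^{-1}\le\rho\le2e$ on $K$. For the term $m=0$ of the second one we use $\|v\|_{L^2}\le C_0\|\p_tv\|_{L^2}$.

The same proofs apply to truncated sums. If the left side of \eqref{prod} is truncated at $M$, the right side can be truncated at $M$. For \eqref{com} it can be truncated at $M-1$. In \eqref{der}, truncation at $M$ for the derivative corresponds to truncation at $M+1$ for $v$.

Finally let $|\alpha|=m$ and $|\alpha'|\le6$. The embedding $H^{n+1}(Q)\subset L^\infty(Q)$ gives
\[
(m!)^{-s}\|\rho^mZ^\alpha\p^{\alpha'}v\|_{L^\infty}\le C(m+1)^{N'}\X{v}{0},
\]
with $N'$ depending only on $n$. Passing from $\theta$ to $\theta'$ produces a factor $(\theta'/\theta)^m$. Summation over $m$ then gives \eqref{cau}.
\end{proof}

\begin{proof}[\bf Proof of \eqref{bops}]
We identify vectors and one-forms by means of $g$. Let
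\[
\mathsf Bh=\dv_gh-\tfrac12d\tr_gh,\qquad \xi^i=-h^{jl}\big(\Gamma^i_{jl}(g)-\Gamma^i_{jl}(\bar g)\big)=O_0h .
\]
The standard variation formulas are
\[
\mathsf v=V'(g)h=\mathsf Bh+\xi,\qquad -2\Ric'(g)h=\Box_gh-\Lie_{\mathsf Bh}g+\mathrm{Riem}*h,
\]
where $*$ denotes a sum of contractions. Hence
\begin{equation}\label{Rlin}
\cR'(g)h=\Box_gh+\Lie_\xi g+\Lie_Vh+\mathrm{Riem}*h+2\Lambda h .
\end{equation}
The components of this tensor are $PU+O_1U$, which defines $\mathcal A$.

We have $g^{-1}=\nu\otimes\nu+\gamma^{ab}\p_a\otimes\p_b$ and $\tr_gh=\zeta+\phi$. So, modulo $O_0U$,
\begin{align*}
\mathsf v(\nu)&=\nu\zeta+\dv\beta-\tfrac12\nu(\zeta+\phi),\\
\mathsf v_a&=\nu\beta_a+\gamma^{bb'}\p_b\sigma_{b'a}+\tfrac1n\p_a\phi-\tfrac12\p_a(\zeta+\phi).
\end{align*}
These are the first two formulas in \eqref{bops}. For the third, write $\p_y=\mathsf N\nu+\mathsf S^a\p_a$. Then
\[
\mathsf N\,H(g)=(\p_y-\mathsf S^a\p_a)\log\sqrt{|\det\gamma|}-\p_a\mathsf S^a .
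\]
The variations of $\log\sqrt{|\det\gamma|}$ and of $\mathsf S^a$ are $\phi/2$ and $\mathsf N\gamma^{ab}\beta_b$. Every other term in $H'(g)h$ contains a first derivative of $g$ and no derivative of $h$.
\end{proof}

\begin{proof}[\bf Proof of \eqref{levi}]
Commuting covariant derivatives, we find
\[
\mathsf B\Box_gh=\Box_g\mathsf Bh+O_1h,\qquad \mathsf B\Lie_\xi g=\Box_g\xi+\Ric(g)\xi,\qquad \mathsf B\Lie_Vh=\nabla_V\mathsf Bh+O_1h .
\]
We apply $\mathsf B$ to \eqref{Rlin} and use $\nabla_V\xi=O_1h$. This gives the linearized Bianchi identity
\[
\mathsf B\,\cR'(g)h=\Box_g\mathsf v+\nabla_V\mathsf v+O_1h .
\]
Put $\mathsf f=PU-\mathcal AU$, and let $\mathcal K_1$ denote any first order operator with constant coefficients plus $O_1$. Contracting with $\nu$, we obtain
\begin{equation}\label{Pv}
P\big(\mathsf v(\nu)\big)=\mathcal K_1\mathsf f+O_1\mathsf v+O_1U .
\end{equation}

Let $\psi_1=\psi-\frac12(\zeta-\phi)$, which is a combination of $\zeta$ and $\psi$ with constant coefficients. By \eqref{bops},
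\[
q_U=\mathsf v(\nu)+\nu\psi_1+O_0U .
\]
This formula and the one for $\mathsf v_a$ show that
\[
O_1\mathsf v=O_1q_U+O_1(\nu\beta)+O_2(\sigma,\zeta,\psi)+O_1U .
\]
Next, $\nu\mathcal AU=O_1(\nu U)+O_1U$. Hence
\[
P\nu\psi_1=\nu P\psi_1+O_2\psi_1=\mathcal K_1\mathsf f+O_1(\nu\beta)+O_2(\sigma,\zeta,\psi)+O_1U .
\]
Finally,
\[
P(O_0U)=O_0PU+O_1U=O_0\mathsf f+O_1U .
\]
Adding the last two identities to \eqref{Pv} gives \eqref{levi}.
\end{proof}

\end{document}
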